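\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{defi}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Reflectionless approximation of almost periodic data]{Reflectionless approximation of almost periodic initial data for the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded uniformly continuous potential can be approximated, uniformly on the whole line, by potentials that are reflectionless above a finite energy. These are the limits of multisolitons on a constant background. The approximants of an almost periodic potential are almost periodic, and for a smooth quasiperiodic potential they converge in $C^\infty$ on the torus. No smallness or arithmetic condition is needed. It follows that, for every frequency vector, a dense set of smooth quasiperiodic data generates KdV solutions that are bounded for all time, with all their derivatives. The rate of approximation characterizes the smoothness of the potential, as in the theorems of Jackson and Bernstein. The proof rests on a shadowing lemma for the Riccati equation, obtained by a Newton scheme without small divisors.
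\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We consider real classical solutions of the KdV equation
\begin{equation}\label{KdV}
\partial_t u - 6u\partial_x u + \partial_x^3 u = 0
\end{equation}
whose initial data are bounded and do not decay at infinity.

For periodic data, the solution moves linearly on a compact torus and is almost periodic in time \cite{McKT}. Deift \cite{De} asked whether almost periodic data also lead to solutions that are almost periodic in time. Egorova \cite{Eg} proved this for a class of limit-periodic data. Binder--Damanik--Goldstein--Luki\'c \cite{BDGL} proved it for small analytic quasiperiodic data with Diophantine frequency, and Eichinger--VandenBoom--Yuditskii \cite{EVY} relaxed their spectral hypotheses. In general the answer is negative, by examples of Chapouto--Killip--Vi\c{s}an \cite{CKV} and Zhang \cite{Zh}. For arbitrary smooth almost periodic data, Wang \cite{Wa} has recently shown that the solution is global and that its $n$-th derivative is $O(|t|^{n+2+\ve})$.

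The positive results all require the Schr\"odinger operator of the initial data to be reflectionless. This property is conserved by the flow \cite{Ry}, and it is what confines the solution to a compact phase space. As stressed in \cite{BDGL}, it is also a basic limitation of the method: a generic continuous quasiperiodic potential has no absolutely continuous spectrum \cite{AD,DL}, so it is not reflectionless on any set of positive measure.

In this paper we show that an arbitrarily small perturbation removes all reflection above a finite energy, whatever the size and the frequencies of the data. To state this, let $H_W=-\partial_x^2+W$, where $W:\R\to\R$ is bounded and continuous. For nonreal $z$, let $\psi_\pm(x;z)$ be nontrivial solutions of $H_W\psi=z\psi$ that are square integrable at $\pm\infty$, and put $m_\pm=\psi_\pm'/\psi_\pm$. We call $W$ reflectionless on an interval $I$ if
\[
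m_+(x;E+i0)=\overline{m_-(x;E+i0)}\quad\text{for a.e. }E\in I.
\]
This condition does not depend on $x$.

\begin{defi}
For $K>0$, we denote by $\M_K$ the set of bounded continuous $W:\R\to\R$ such that $\sigma(H_W)\subset[-K^2,\infty)$ and $W$ is reflectionless on $(K^2,\infty)$.
\end{defi}

Up to the additive constant $K^2$, these are the generalized reflectionless potentials of Lundina and Marchenko \cite{Lu,Ma}, that is, the locally uniform limits of multisolitons with a common lower bound on the spectrum. We write $\T=\R/2\pi\mathbb Z$.

\begin{theorem}\label{TQ}
Let $\omega\in\R^\nu$ and let $F\in C^\infty(\T^\nu)$ be real. For all large $K$ there is a real $F_K\in C^\infty(\T^\nu)$ such that:
\begin{enumerate}[(i)]
\item for all $r$ and $n$, we have $\|F_K-F\|_{C^r(\T^\nu)}=O(K^{-n})$ as $K\to\infty$; if $F$ is analytic, this improves to $O(e^{-cK})$ for some $c>0$;
\item for every $\theta$, the potential $W(x)=F_K(\theta+\omega x)$ belongs to $\M_K$; in particular, the spectrum of $H_W$ contains $(K^2,\infty)$ and is purely absolutely continuous there;
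\item the solution of \eqref{KdV} with $u(\cdot,0)=W$ is global. For every $t$, the function $u(\cdot,t)$ belongs to $\M_K$ and is quasiperiodic with frequency vector $\omega$, and
\begin{equation}\label{bounded}
\sup_{(x,t)\in\R^2}|\partial_x^nu(x,t)|\le C_nK^{n+2},\qquad n\ge0,
\end{equation}
where $C_n$ depends only on $n$.
\end{enumerate}
\end{theorem}

\begin{remark}
The vector $\omega$ may be Liouville or resonant, and $F$ may be arbitrarily large. Thus, for every $\omega$, the data whose KdV orbit is bounded and precompact in $C^\infty_{\rm loc}(\R)$ are dense in $C^\infty(\T^\nu)$.
\end{remark}

Absolutely continuous spectrum at high energies is classical for analytic $F$ and Diophantine $\omega$ \cite{DS,El}. In that setting it is typically interrupted by infinitely many gaps, and the proofs depend on the control of small divisors. The correction in Theorem~\ref{TQ} closes all of these gaps at once.

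Quasiperiodicity plays no role in the construction, and the general result concerns an arbitrary flow. Let $\Omega$ be a compact metric space with a continuous flow $T_x$. A real function $V\in C(\Omega)$ generates the potentials $V_p(x)=V(T_xp)$, $p\in\Omega$.

\begin{theorem}\label{Tflow}
There is an absolute constant $C$ with the following property. If $V\in C(\Omega)$ is real and $K>0$ obeys $K^2\ge C\|V\|_\infty$, then there is a real $W\in C(\Omega)$ such that:
\begin{enumerate}[(i)]
\item $W_p\in\M_K$ for every $p\in\Omega$;
\item $\displaystyle \|W-V\|_\infty\le C\sup_{|x|\le1/K}\|V\circ T_x-V\|_\infty+CK^{-2}\|V\|_\infty^2$;
\item for every $p$, the Fourier transform of $W_p-V_p$ vanishes on $(-K/16,K/16)$.
\end{enumerate}
\end{theorem}

Every bounded uniformly continuous potential is covered: take for $\Omega$ the closure of its translates under locally uniform convergence. In particular, every almost periodic potential is a uniform limit of almost periodic elements of $\bigcup_K\M_K$, whose frequencies lie in its own frequency module. The theorem applies equally to random potentials and to potentials generated by chaotic flows. By (iii), it suffices to change the short waves. Put differently, any bounded uniformly continuous profile that is small compared with $K^2$ has the same long wave part as some element of $\M_K$.

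The sets $\M_K$ therefore act as nonlinear counterparts of the spaces of band-limited functions. The next theorem makes the analogy exact at the level of rates. For bounded $V:\R\to\R$, let
\[
d_K(V)=\inf\{\|V-W\|_\infty : W\in\M_K\},
\]
and for noninteger $s>0$ let $C^s_b(\R)$ be the space of functions with finite H\"older norm of order $s$ on $\R$.

\begin{theorem}\label{TJB}
Let $V:\R\to\R$ be bounded. Then:
\begin{enumerate}[(i)]
\item $d_K(V)\to0$ as $K\to\infty$ if and only if $V$ is uniformly continuous;
\item for noninteger $s>0$, $d_K(V)=O(K^{-s})$ if and only if $V\in C^s_b(\R)$.
\end{enumerate}
\end{theorem}

Let us compare these statements with earlier approximation results. Marchenko--Ostrovskii \cite{MO} approximated periodic potentials by finite gap potentials of the same period. Theorem~\ref{Tflow} on a circle gives such approximants with an error bound that does not depend on the period. Levitan \cite{Le} and Sodin--Yuditskii \cite{SY} (see also \cite{GY}) obtained uniform finite gap approximation for almost periodic potentials that are already reflectionless and have a sufficiently thick spectrum. The closure of the multisolitons has been studied through its spectral data in \cite{Ma,Ko,HMR} and through dressing in \cite{DZZ}. Those parametrizations, like the approximation theorems of Poltoratski--Remling \cite{PR}, are adapted to convergence on compact sets, which does not preserve almost periodicity. We are not aware of an earlier theorem that approximates a general almost periodic potential by elements of $\bigcup_K\M_K$ on the whole line.

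We should also say what is not proved here. Theorem~\ref{TQ} gives boundedness and a compact phase space for a dense set of data, but it does not give almost periodicity in time. The approximants may still have reflection below $K^2$. We do not decide whether Deift's question has a positive answer on a uniformly dense set, or whether finite gap potentials are uniformly dense among all almost periodic ones.

The proof is based on the Riccati equation. Membership in $\M_K$ amounts to the existence of a solution that is bounded in $x$ and analytic in the spectral parameter near infinity. Approximate solutions of this kind are easy to find, and we show that each sufficiently accurate one lies near an exact one. As in Moser's method of modifying terms \cite{Mo}, the obstruction at each Newton step is absorbed by a change in the equation, here by a change of the potential. The correction is a contour integral of infinitesimal Darboux transformations. The contour stays away from the real axis, so only hyperbolic linear equations have to be solved, and no arithmetic enters.

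Section~\ref{sec2} reviews the classes $\M_K$ and proves a Bernstein inequality for them. Section~\ref{sec3} contains the shadowing lemma. Theorems~\ref{Tflow} and~\ref{TJB} are proved in Section~\ref{sec4}, and Theorem~\ref{TQ} in Section~\ref{sec5}.

\section{Reflectionless Potentials and a Bernstein Inequality}\label{sec2}

In this section we relate $\M_K$ to the Riccati equation and derive the estimates needed later. Note first that the classes $\M_K$ increase with $K$, and that for $a>0$ the scaling $W\mapsto a^2W(a\,\cdot)$ maps $\M_K$ onto $\M_{aK}$.

We will use the following theorem of Marchenko \cite{Ma}; see also \cite{Ko,HMR}. If $U$ is reflectionless on $(0,\infty)$ and $\sigma(H_U)\subset[-R^2,\infty)$, then for each $x$ there is a positive measure $\rho_x$ on $[-R,R]$, of mass at most $R^2$, such that
\begin{equation}\label{marchenko}
m_\pm(x;\zeta^2)=\pm i\zeta+\int\frac{d\rho_x(s)}{s\mp i\zeta}\quad(\im\zeta>0),\qquad U(x)=-2\rho_x(\R).
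\end{equation}
For $W\in\M_K$ this applies to $U=W-K^2$ with $R^2=2K^2$, and gives
\begin{equation}\label{supbound}
-3K^2\le W\le K^2.
\end{equation}
It also shows that the functions $m_\pm$ of $W$ extend continuously to $(K^2,\infty)$ from above, with $\pm\im m_\pm>0$. Hence this interval consists of purely absolutely continuous spectrum.

If $\psi$ is a nonvanishing solution of $H_W\psi=k^2\psi$ and $m=\psi'/\psi=ik+\mu$, then
\begin{equation}\label{riccati}
\mu'+2ik\mu+\mu^2=W.
\end{equation}
Primes always denote derivatives in $x$. We call a function of $k$ \emph{symmetric} if $\overline{\mu(k)}=\mu(-\bar k)$. Given $\mu$, we always write
\[
m(k)=ik+\mu(k),\qquad q(k)=m(k)-m(-k).
\]

\begin{lemma}\label{Lsign}
Let $\mu$ be holomorphic and symmetric near the circle $|k|=R$, where $R\ge1$, and let $|\mu|+|\partial_k\mu|\le1/10$ on this circle. Then, for $|k|=R$,
\[
|q(k)-2ik|\le\tfrac15,\qquad \sgn(\im k)\re q(k)\le-\tfrac32|\im k|.
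\]
\end{lemma}

\begin{proof}
The first bound is clear. By symmetry, $\re(\mu(k)-\mu(-k))$ vanishes at $k=\pm R$. Its derivative with respect to arc length is at most $1/5$ in modulus, and the distance along the circle from $k$ to $\{\pm R\}$ is at most $\frac\pi2|\im k|$. Thus $|\re q(k)+2\im k|\le\frac\pi{10}|\im k|$.
\end{proof}

Suppose that $\mu(x,k)$ solves \eqref{riccati} and satisfies the hypotheses of Lemma~\ref{Lsign} for every $x$. Subtracting the equations at $k$ and $-k$ gives $q'=-(m(k)+m(-k))q$, that is, $2m=q-q'/q$. Therefore the solution $\psi(x,k)=\exp\int_0^xm(y,k)\,dy$ of $H_W\psi=k^2\psi$ obeys
\begin{equation}\label{decay}
|\psi(y,k)|^2\le2e^{-\frac32|\im k||y-x|}\,|\psi(x,k)|^2\qquad\text{if }(y-x)\im k>0.
\end{equation}

\begin{lemma}\label{Lmember}
Let $W:\R\to\R$ be bounded and continuous. Assume that \eqref{riccati} has a solution $\mu(x,k)$ for $x\in\R$ and $|k|>2$ that is holomorphic and symmetric in $k$ and obeys $|\mu|+|\partial_k\mu|\le1/10$. Then $W\in\M_2$.
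\end{lemma}

\begin{proof}
By \eqref{decay}, we have $m_\pm(x;k^2)=m(x,\pm k)$ for $k$ in the open first quadrant with $|k|>2$. For real $k$, symmetry gives $m(x,-k)=\overline{m(x,k)}$, so $W$ is reflectionless on $(4,\infty)$. For $k=is$ with $s>2$, the function $m$ is real and
\[
H_W+s^2=(-\partial_x-m)(\partial_x-m)\ge0.
\]
Hence $\sigma(H_W)\subset[-4,\infty)$.
\end{proof}

Bounds for the derivatives of a single element of $\M_K$ go back to \cite{Lu,Ma}. For Theorem~\ref{TJB} we need a version for differences.

\begin{prop}\label{Pbern}
Elements of $\M_K$ are smooth, and for all $W,\tilde W\in\M_K$ and $n\ge0$,
\[
\|\partial_x^n(W-\tilde W)\|_\infty\le C_nK^n\|W-\tilde W\|_\infty.
\]
\end{prop}

\begin{proof}
By scaling, assume $K=1$. Substitute $\zeta=k\sqrt{1-k^{-2}}$ in \eqref{marchenko}, with $U=W-1$. This gives a function $m(x,k)=ik+\mu(x,k)$, holomorphic and symmetric in $|k|>1$, that agrees with the function $m_\pm(x;k^2)$ of $W$ when $\pm\im k>0$. It obeys $|\mu|\le C/|k|$ for $|k|\ge3$, with an absolute constant. So there is an absolute $R\ge3$ for which Lemma~\ref{Lsign} and \eqref{decay} apply on $|k|=R$. The same holds for $\tilde W$.

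Let $\delta=\|W-\tilde W\|_\infty$. We integrate the identity
\[
\big((\mu-\tilde\mu)\psi\tilde\psi\big)'=(W-\tilde W)\psi\tilde\psi
\]
from $x$ to $\sgn(\im k)\infty$. By \eqref{decay}, this yields $|\mu-\tilde\mu|\le2\delta/|\im k|$ on $|k|=R$. On this circle $|1-R^2/k^2|=2|\im k|/R$. The maximum principle, applied to $(1-R^2/k^2)(\mu-\tilde\mu)$ outside the circle, now gives
\[
|\mu(x,k)-\tilde\mu(x,k)|\le C\delta,\qquad |k|\ge2R.
\]
Expand $\mu=\sum_{j\ge1}c_j(x)(2ik)^{-j}$. Cauchy's estimates give $|c_j|,|\tilde c_j|\le C_j$ and $|c_j-\tilde c_j|\le C_j\delta$. Comparing coefficients in the integrated form of \eqref{riccati}, we find
\[
c_1=W,\qquad c_j'=-c_{j+1}-\sum_{l=1}^{j-1}c_lc_{j-l}.
\]
Thus $\partial_x^nW$ is a universal polynomial in $c_1,\dots,c_{n+1}$, and the estimate follows.
\end{proof}

The invariance of $\M_K$ under the KdV flow is known \cite{Ma,Ko}. We record it in the form that we need.

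\begin{prop}\label{PKdV}
If $W\in\M_K$, then \eqref{KdV} has a unique solution $u\in C^\infty(\R;C_b^\infty(\R))$ with $u(\cdot,0)=W$. It remains in $\M_K$ and obeys \eqref{bounded}.
\end{prop}

\begin{proof}
By \eqref{supbound} and Proposition~\ref{Pbern} with $\tilde W=0$, every element of $\M_K$ obeys $\|\partial_x^nW\|_\infty\le C_nK^{n+2}$. For smooth data with all derivatives bounded, existence and uniqueness in the stated class is \cite[Theorem 1.1]{Wa}. Along a solution for which $u$, $\partial_xu$ and $\partial_tu$ are bounded on finite time strips, the spectrum is constant, and so is $|(\overline{m_+}-m_-)/(m_+-m_-)|$ at almost every point of the absolutely continuous spectrum; see \cite{Ry} and \cite[Section 3]{BDGL}. Hence $u(\cdot,t)\in\M_K$ for all $t$, which implies \eqref{bounded}.
\end{proof}

\section{A Shadowing Lemma for the Riccati Equation}\label{sec3}

In this section we correct an approximate solution of \eqref{riccati} to an exact one. We first set up function algebras that cover all of our applications.

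Let $(\Omega,T_x)$ be as in Theorem~\ref{Tflow}, and let $\nu\ge0$ and $\omega\in\R^\nu$. For an integer $r\ge0$ and $\lambda>0$, let $\A=\A_{r,\lambda}$ consist of the complex functions on $\Omega\times\T^\nu$ whose $\theta$-derivatives up to order $r$ are continuous, with the norm
\[
\|f\|=\sum_{|\alpha|\le r}\frac{\lambda^{|\alpha|}}{\alpha!}\|\partial_\theta^\alpha f\|_\infty.
\]
This is a Banach algebra with $\|1\|=1$. At each point, the Taylor polynomial of $e^f$ of order $r$ agrees with that of $e^{c}\sum_{j\le r}(f-c)^j/j!$, where $c$ is the value of $f$ at that point. Estimating coefficient by coefficient, we obtain
\begin{equation}\label{exp}
\|e^f\|\le(1+\|f\|)^r\,e^{\sup\re f}.
\end{equation}
The maps $(\tau_xf)(p,\theta)=f(T_xp,\theta+\omega x)$ form a strongly continuous group of isometric automorphisms of $\A$. We write $f'$ for its generator applied to $f$, and $\A^1$ for the domain of the generator, which is a Banach algebra in the graph norm. Below, $C$ denotes absolute constants and $C_r$ denotes constants that depend only on $r$.

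Let $D_R=\{|k|\ge R\}\cup\{\infty\}$. We call $\mu$ \emph{admissible on $D_R$} if it is a symmetric holomorphic map from a neighborhood of $D_R$ to $\A^1$ and $\mu(\infty)=0$. Its potential and its error are
\[
W[\mu]=\lim_{k\to\infty}2ik\mu(k),\qquad e[\mu]=\mu'+2ik\mu+\mu^2-W[\mu].
\]
The function $W[\mu]$ is real, while $e[\mu]$ is holomorphic, symmetric, and zero at infinity. We use the norms
\[
\|f\|_R=\sup_{|k|\ge R}\|f(k)\|,\qquad [f]_R=\sup_{|k|\ge R}\big(\|f(k)\|+\|\partial_kf(k)\|\big).
\]

\begin{prop}\label{Pshadow}
For each $r$ there is $\delta_r>0$ with the following property. Let $\mu$ be admissible on $D_1$, with $[\mu]_1\le1/100$ and $\|e[\mu]\|_1\le\delta_r$. Then there is a real $W\in\A$ whose restriction to every orbit belongs to $\M_2$, and
\begin{equation}\label{shadow}
\|W-W[\mu]\|\le C_r\|e[\mu]\|_1.
\end{equation}
The procedure that produces $W$ does not depend on $r$ or $\lambda$, and it acts on each orbit separately. If the hypotheses hold for $r=0$ and $\mu$ is admissible for every $r$, then $W$ is smooth in $\theta$.
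\end{prop}

The Newton step requires an approximate inverse of $\partial_x+2m(k)$ that is holomorphic in $k$ across the real axis. We are allowed to ignore terms independent of $k$, since they only change the potential. The inverse will be built from the kernel
\[
L(k,\kappa)=1+\frac{d(k,\kappa)^2}{k^2-\kappa^2},\qquad d(k,\kappa)=m(k)-m(-\kappa).
\]
With $\beta=\mu(k)-\mu(-\kappa)$, it can also be written as
\begin{equation}\label{kernel}
L(k,\kappa)=\frac{-2\kappa+2i\beta}{k-\kappa}+\frac{\beta^2}{k^2-\kappa^2}.
\end{equation}
When $e=g=0$, the following identity describes the familiar variation of the Weyl function generated by a squared eigenfunction.

\begin{lemma}\label{Lid}
Let $\mu$ be admissible on $D_R$, let $e=e[\mu]$, and let $k,\kappa\in D_R$ be finite with $k^2\ne\kappa^2$. If $\phi\in\A^1$ and $\phi'-2m(-\kappa)\phi=g$, then
\begin{equation}\label{identity}
\big(\partial_x+2m(k)\big)(L\phi)=Lg+4m(-\kappa)\phi+\frac{2d\,\big(e(k)-e(-\kappa)\big)}{k^2-\kappa^2}\,\phi.
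\end{equation}
\end{lemma}

\begin{proof}
We have $m'+m^2=W[\mu]-k^2+e(k)$. Subtracting the same equation at $-\kappa$ gives
\begin{equation}\label{deq}
d'+\big(m(k)+m(-\kappa)\big)d=\kappa^2-k^2+e(k)-e(-\kappa).
\end{equation}
Consequently,
\begin{align*}
\big(\partial_x+2m(k)\big)(d^2\phi)&=d^2g+2d\phi\,\big(\kappa^2-k^2+e(k)-e(-\kappa)\big),\\
\big(\partial_x+2m(k)\big)\phi&=g+2d\phi+4m(-\kappa)\phi.
\end{align*}
Divide the first line by $k^2-\kappa^2$ and add the second.
\end{proof}

\begin{lemma}\label{Lstep}
There is an absolute constant $B\ge1$ such that the following holds. Let $1\le R<R+\Delta\le2$ and $0<\ve\le1/2$. Let $\mu$ be admissible on $D_R$, with $[\mu]_R\le1/10$ and $\eta:=\|e[\mu]\|_R\le\ve/4$. Then there is $h$, admissible on $D_{R+\Delta}$, such that
\begin{align}
[h]_{R+\Delta}&\le C_r\Delta^{-2}\ve^{-r-1}\eta,\label{step1}\\
\|e[\mu+h]\|_{R+\Delta}&\le B\Delta^{-1}\ve\eta+C_r\Delta^{-2}\ve^{-2r-2}\eta^2.\label{step2}
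\end{align}
If the hypotheses hold for $r=0$ and $\mu$ is admissible for every $r$, then so is $h$.
\end{lemma}

\begin{proof}
Write $e=e[\mu]$. For $|\kappa|\ge R$ we have $\|q(\kappa)-2i\kappa\|\le1/5$, so $q(\kappa)$ is invertible and $\|q(\kappa)^{-1}\|\le1/|\kappa|$. Define
\[
g(\kappa)=\frac{2\kappa\,e(\kappa)}{q(\kappa)^2}.
\]
Then $\|g(\kappa)\|\le2\eta$, and $g(\kappa)=O(\kappa^{-2})$ at infinity.

Fix $k$ with $|k|>R$. As a function of $\kappa$, the kernel $L(k,\kappa)$ is bounded near infinity, by \eqref{kernel}. It is regular at $\kappa=-k$, where $d$ vanishes. At $\kappa=k$ it has a simple pole with residue $-q(k)^2/(2k)$. The residue theorem outside the circle $|\kappa|=R$ therefore gives the reproducing formula
\begin{equation}\label{reproduce}
\frac1{2\pi i}\oint_{|\kappa|=R}L(k,\kappa)g(\kappa)\,d\kappa=e(k).
\end{equation}
Here and below the circle is oriented counterclockwise.

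Next we split the circle into
\[
\Gamma=\{|\kappa|=R,\ |\im\kappa|\ge\ve\},\qquad\Gamma_0=\{|\kappa|=R,\ |\im\kappa|<\ve\},
\]
and solve $\phi'-2m(-\kappa)\phi=g(\kappa)$ for $\kappa\in\Gamma$. Equation \eqref{deq} is also valid for $k=\kappa$, where $d=q(\kappa)$. It shows that the equation for $\phi$ is equivalent to
\[
(q\phi)'+a\,q\phi=qg,\qquad a=q(\kappa)-\frac{e(\kappa)-e(-\kappa)}{q(\kappa)}.
\]
We have $\|a-q\|\le2\eta\le\ve/2$ and $\|a\|\le6$. By Lemma~\ref{Lsign}, $\sgn(\im\kappa)\re a\le-\ve$ at every point of $\Omega\times\T^\nu$. So the equation has exactly one bounded solution, namely
\begin{equation}\label{phi}
\phi(\kappa)=-q^{-1}\int_0^{\pm\infty}\exp\Big(\int_0^x\tau_ya\,dy\Big)\,\tau_x(qg)\,dx,\qquad\pm\im\kappa>0.
\end{equation}
By \eqref{exp}, the exponential has norm at most $(1+6|x|)^re^{-\ve|x|}$. Hence
\begin{equation}\label{phibound}
\|\phi(\kappa)\|\le C_r\ve^{-r-1}\eta,
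\end{equation}
and $\phi$ is a continuous map from $\Gamma$ to $\A^1$.

The correction is
\begin{equation}\label{h}
h(k)=-\frac1{2\pi i}\int_\Gamma L(k,\kappa)\phi(\kappa)\,d\kappa,\qquad|k|>R.
\end{equation}
By \eqref{kernel}, $h$ is holomorphic with values in $\A^1$ and vanishes at infinity. To see that it is symmetric, note that $\kappa g(\kappa)$ is symmetric, and so is $\kappa\phi(\kappa)$, by uniqueness of the bounded solution. Also $\overline{L(k,\kappa)}=L(-\bar k,-\bar\kappa)$, and the real measure $d\kappa/(2\pi i\kappa)$ on $\Gamma$ is invariant under $\kappa\mapsto-\bar\kappa$. Thus $h$ is admissible on $D_{R+\Delta}$.

For $|\kappa|=R$ and $|k|\ge R+\Delta/2$, we have
\begin{equation}\label{kernelbound}
\|L(k,\kappa)\|+\frac{\|d(k,\kappa)\|}{|k^2-\kappa^2|}\le\frac C\Delta.
\end{equation}
So $\|h\|_{R+\Delta/2}\le C_r\Delta^{-1}\ve^{-r-1}\eta$, and Cauchy's estimate gives \eqref{step1}.

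Finally, integrate \eqref{identity} over $\Gamma$ and use \eqref{reproduce}. The result is
\[
h'+2mh=-e+w+E_1-E_2,
\]
where $w$ does not depend on $k$ and
\[
E_1(k)=\frac1{2\pi i}\int_{\Gamma_0}Lg\,d\kappa,\qquad
E_2(k)=\frac1{2\pi i}\int_\Gamma\frac{2d\,\big(e(k)-e(-\kappa)\big)}{k^2-\kappa^2}\,\phi\,d\kappa.
\]
It follows that $e[\mu+h]=E_1-E_2+h^2+w-W[h]$. The functions $e[\mu+h]$, $E_1$, $E_2$ and $h$ vanish at infinity, so $w=W[h]$ and
\[
e[\mu+h]=E_1-E_2+h^2.
\]
The length of $\Gamma_0$ is at most $2\pi\ve$. Hence \eqref{kernelbound} gives $\|E_1\|_{R+\Delta}\le B\Delta^{-1}\ve\eta$ with an absolute constant $B$. By \eqref{phibound} and \eqref{kernelbound}, $\|E_2\|_{R+\Delta}\le C_r\Delta^{-1}\ve^{-r-1}\eta^2$. Together with the bound on $h$, this proves \eqref{step2}.

For the last statement, observe that the nonvanishing of $q$ and the sign condition on $\re a$ are pointwise properties. By \eqref{exp}, they suffice for \eqref{phi} and \eqref{h} to converge in each algebra in which $\mu$ is admissible.
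\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pshadow}]
For $n\ge0$, put
\[
R_n=2-2^{-n},\qquad\Delta_n=R_{n+1}-R_n=2^{-n-1},\qquad\ve_n=\frac{\Delta_n^2}{2B}.
\]
Starting from $\mu_0=\mu$, let $\mu_{n+1}=\mu_n+h_n$, where $h_n$ is given by \eqref{h} with the parameters $R_n$ and $\ve_n$. These parameters do not depend on $r$ or $\lambda$, and \eqref{phi} acts on each orbit separately. Write $\eta_n=\|e[\mu_n]\|_{R_n}$. By Lemma~\ref{Lstep}, there is $A=A(r)\ge32B$ such that, whenever $[\mu_n]_{R_n}\le1/10$ and $A^{n+1}\eta_n\le1$, the step is defined and
\begin{equation}\label{recursion}
[h_n]_{R_{n+1}}\le A^{n+1}\eta_n,\qquad\eta_{n+1}\le\big(\tfrac12\Delta_n+A^{n+1}\eta_n\big)\eta_n.
\end{equation}

Let $b_n=2^{-n(n+1)/2}$, so that $b_{n+1}=\Delta_nb_n$. Suppose that for some index $j$ and some $\eta\ge0$,
\begin{equation}\label{start}
[\mu_j]_{R_j}\le\frac1{25},\qquad\eta_j\le\eta b_j,\qquad\eta\sum_{n\ge j}(2A)^{n+1}b_n\le\frac1{100}.
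\end{equation}
We claim that $\eta_n\le\eta b_n$ and $[\mu_n]_{R_n}\le[\mu_j]_{R_j}+1/100$ for all $n\ge j$. Indeed, if this holds up to $n$, then $A^{n+1}\eta_n\le\Delta_n/100$. So \eqref{recursion} applies and gives
\[
\eta_{n+1}\le\Delta_n\eta_n\le\eta b_{n+1},\qquad\sum_{l=j}^n[h_l]_{R_{l+1}}\le\eta\sum_{l\ge j}A^{l+1}b_l\le\frac1{100}.
\]

The series in \eqref{start} converges. Hence, if $\delta_r$ is small, \eqref{start} holds with $j=0$ and any $\eta\in[\eta_0,\delta_r]$. Taking $\eta=\eta_0$, we find that $\mu_n$ converges uniformly on $D_2$ to a function $\mu_\infty$ and that $\sum_n\|h_n\|_2\le C_r\eta_0$. Cauchy's estimate gives $\|W[h_n]\|\le4\|h_n\|_2$. Thus $W[\mu_n]$ converges to a real $W\in\A$ that obeys \eqref{shadow}. Since $\eta_n\to0$ and the generator of $\tau_x$ is closed, $\mu_\infty$ solves \eqref{riccati} for $|k|>2$. There it is holomorphic and symmetric, and $\|\mu_\infty\|+\|\partial_k\mu_\infty\|\le1/50$. By Lemma~\ref{Lmember}, the restriction of $W$ to every orbit is in $\M_2$.

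It remains to prove smoothness. Assume that the hypotheses hold for $r=0$ and that $\mu$ is admissible for every $r$. Then each $\mu_n$ is admissible for every $r$, and in the supremum norm we have $[\mu_n]_{R_n}\le1/50$ and $\eta_n\le\delta_0b_n$. Fix $r$, and choose $j$ so large that the last condition in \eqref{start} holds with $A=A(r)$ and $\eta=2\delta_0$. As $\lambda\to0$, the norm of $\A_{r,\lambda}$ tends to the supremum norm, uniformly on bounded subsets of $\A_{r,1}$. So the first two conditions in \eqref{start} hold in $\A_{r,\lambda}$ for small $\lambda$. The same sequence therefore converges in $\A_{r,\lambda}$, and $W\in\A_{r,\lambda}$.
\end{proof}

\section{Construction of Reflectionless Approximants}\label{sec4}

In this section we produce an approximate solution from a given potential and apply Proposition~\ref{Pshadow}. We first treat small potentials with $K=2$, and then rescale.

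For $M\in C_c^\infty(\R)$, let $M(D)f=\int\check M(y)\tau_{-y}f\,dy$ be the corresponding Fourier multiplier along the orbits. Its norm on $\A$ is at most $\|\check M\|_{L^1}$. Fix a real even function $\chi\in C_c^\infty((-1/2,1/2))$ that equals $1$ on $[-1/4,1/4]$, and let $P=\chi(D)$.

\begin{lemma}\label{Linit}
There is an absolute constant $c>0$ such that for every real $V\in\A$ with $\|V\|\le c$ there is $\mu$, admissible on $D_1$, with
\[
[\mu]_1\le C\|V\|,\qquad W[\mu]=PV,\qquad e[\mu]=(1-P)\mu^2.
\]
\end{lemma}

\begin{proof}
Let $S(k)$ be the multiplier with symbol $\chi(\xi)/(i\xi+2ik)$. For $|k|>1/4$, the denominator does not vanish on the support of $\chi$. Hence $S(k)$ is a holomorphic family of bounded operators from $\A$ to $\A^1$ that vanishes at infinity. For $|k|\ge1/3$, its kernel has $L^1$ norm at most $C$. Moreover,
\[
(\partial_x+2ik)S(k)=P,\qquad\overline{S(k)f}=S(-\bar k)\bar f.
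\]
If $c$ is small, the equation
\begin{equation}\label{fixed}
\mu(k)=S(k)\big(V-\mu(k)^2\big)
\end{equation}
is solved by iteration from $\mu=0$, uniformly in $|k|\ge1/3$, and $\|\mu(k)\|\le C\|V\|$. The solution is admissible on $D_1$, and Cauchy's estimate bounds $[\mu]_1$. Applying $\partial_x+2ik$ to \eqref{fixed} gives $\mu'+2ik\mu=PV-P\mu^2$, which implies both identities.
\end{proof}

For real $V$ with $\|V\|_\infty$ small, let $\Pi V$ be the potential obtained by applying Proposition~\ref{Pshadow} to this $\mu$. Put $N(V)=\Pi V-PV$. Neither step depends on $r$ or $\lambda$. So there are $c_r>0$ such that, in $\A_{r,\lambda}$,
\begin{equation}\label{Nbound}
\|N(V)\|\le C_r\|(1-P)\mu^2\|_1\le C_r\|V\|^2\qquad\text{if }\|V\|\le c_r.
\end{equation}
If $V$ is smooth in $\theta$ and $\|V\|_\infty<c_0$, then $\Pi V$ is smooth in $\theta$. Indeed, for every $r$, Lemma~\ref{Linit} applies in $\A_{r,\lambda}$ when $\lambda$ is small, so the last statement of Proposition~\ref{Pshadow} applies.

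For general $V$ and large $K$, we apply this construction to the potential $4K^{-2}V$ and the flow $\tau_{2x/K}$, and multiply the result by $K^2/4$. We denote the outcome by $\Pi_KV$. By scaling, its restriction to every orbit of the original flow is in $\M_K$. In terms of the original flow, $P$ becomes $P_K=\chi(2D/K)$.

\begin{proof}[Proof of Theorem~\ref{Tflow}]
By the scaling just described, we may assume that $K=2$ and that $\|V\|_\infty$ is below a small absolute constant. The function $\Pi V$ already satisfies (i) and (ii). To obtain (iii), we first show that
\begin{equation}\label{Lip}
\|N(V_1)-N(V_0)\|_\infty\le C\rho\,\|V_1-V_0\|_\infty
\end{equation}
for distinct real $V_0,V_1\in C(\Omega)$ of norm at most $\rho\le c_1/2$.

Take $\nu=1$, $\omega=0$, $r=1$ and $\lambda=2\rho/\|V_1-V_0\|_\infty$. The function
\[
V^\theta=\tfrac12(V_0+V_1)+\tfrac12(V_1-V_0)\sin\theta
\]
on $\Omega\times\T$ has norm at most $2\rho$ in $\A_{1,\lambda}$. The construction acts on each value of $\theta$ separately, so \eqref{Nbound} gives $\lambda\|\partial_\theta N(V^\theta)\|_\infty\le C\rho^2$. Integrating over $|\theta|\le\pi/2$ proves \eqref{Lip}.

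Now let $Q=\chi(2D)$, so that $PQ=Q$. By \eqref{Nbound} and \eqref{Lip}, the map $U\mapsto V-QN(U)$ is a contraction of the ball $\|U\|_\infty\le2\|V\|_\infty$ in $C(\Omega,\R)$. Let $U$ be its fixed point and put $W=\Pi U$. Then (i) holds, and
\[
W-V=PU+N(U)-V=-(1-P)V+(1-Q)N(U).
\]
The symbols of $1-P$ and $1-Q$ vanish on $(-1/8,1/8)$, which proves (iii). For (ii), we use \eqref{Nbound} and
\[
\|(1-P)V\|_\infty\le\int|\check\chi(y)|(1+|y|)\,dy\ \sup_{|x|\le1}\|\tau_xV-V\|_\infty.\qedhere
\]
\end{proof}

For more regular potentials, the first inequality in \eqref{Nbound} gives better rates.

\begin{lemma}\label{Lrate}
Let $X$ be a Banach algebra, continuously embedded in $\A$, on which every $M(D)$ acts with norm at most $\|\check M\|_{L^1}$. If $V\in X$ is real, then for all large $K$,
\[
\|\Pi_KV-V\|\le2\|V\|_X\,\|1-P_K\|_{X\to\A}.
\]
\end{lemma}

\begin{proof}
For large $K$, the function $4K^{-2}V$ is small in both $X$ and $\A$. The iteration that solves \eqref{fixed} for the rescaled problem then converges in $X$, and $\|\mu(k)^2\|_X\le CK^{-4}\|V\|_X^2$. By \eqref{Nbound},
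\[
\|\Pi_KV-P_KV\|\le C_rK^{-2}\|V\|_X^2\,\|1-P_K\|_{X\to\A}.
\]
It remains to add $\|V-P_KV\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TJB}]
Let $V$ be uniformly continuous. The closure $\Omega$ of its translates under locally uniform convergence is compact, and $V$ is generated by the continuous function $p\mapsto p(0)$ on $\Omega$. Theorem~\ref{Tflow} gives $d_K(V)\to0$. Conversely, elements of $\M_K$ are Lipschitz, so their uniform limits are uniformly continuous. This proves (i).

Let $V\in C_b^s(\R)$. Take for $X$ the space of functions in $C(\Omega)$ whose restrictions to orbits are uniformly bounded in $C_b^s(\R)$. A multiple of its natural norm makes it a Banach algebra, and it contains $p\mapsto p(0)$. All moments of $\check\chi$ of positive order vanish, so Taylor's formula gives $\|1-P_K\|_{X\to C(\Omega)}=O(K^{-s})$. By Lemma~\ref{Lrate}, $d_K(V)=O(K^{-s})$.

Conversely, assume that $d_K(V)=O(K^{-s})$. Choose $W_j\in\M_{2^j}$ for $j\ge0$ with $\|V-W_j\|_\infty=O(2^{-js})$. Then $V=W_0+\sum_jG_j$, where $G_j=W_{j+1}-W_j$. Proposition~\ref{Pbern} gives $\|\partial_x^nG_j\|_\infty=O(2^{j(n-s)})$ for every $n$. So the series can be differentiated $l=\lfloor s\rfloor$ times, and for $0<|y|\le1$,
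\[
\sum_j\big|\partial_x^lG_j(x+y)-\partial_x^lG_j(x)\big|\lesssim\sum_j2^{j(l-s)}\min(1,2^j|y|)\lesssim|y|^{s-l}.
\]
Since $W_0$ has bounded derivatives of all orders, $V\in C_b^s(\R)$.
\end{proof}

\section{Application to Quasi-Periodic Initial Data}\label{sec5}

We now specialize to the case in which $\Omega$ is a point. Then $\A_{r,1}=C^r(\T^\nu)$, and $P_K$ multiplies the Fourier coefficient $\hat f(j)$, $j\in\mathbb Z^\nu$, by $\chi(2j\cdot\omega/K)$. In particular, $1-P_K$ annihilates all Fourier modes with $|j\cdot\omega|\le K/8$. These include all modes with $|j|\le aK$, where $a=1/(8(1+|\omega|))$ and $|\cdot|$ is the Euclidean norm. Only this upper bound on $|j\cdot\omega|$ will be used.

\begin{proof}[Proof of Theorem~\ref{TQ}]
Put $F_K=\Pi_KF$. For large $K$ this function is defined, real and smooth, by the discussion following \eqref{Nbound}. Its restriction to every orbit is in $\M_K$. Together with the observation after \eqref{supbound}, this proves (ii).

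For (i), we apply Lemma~\ref{Lrate} with $\A=\A_{r,1}$ and the weighted Wiener algebra $X$ with norm
\[
\|f\|_X=\sum_{j\in\mathbb Z^\nu}v(j)|\hat f(j)|.
\]
If $v(j)=(1+|j|)^{r+n}$, then $F\in X$ and $\|1-P_K\|_{X\to\A}=O(K^{-n})$. If $F$ is analytic, then $F\in X$ for the weight $v(j)=e^{\rho|j|}$ with some $\rho>0$, and $\|1-P_K\|_{X\to\A}=O(e^{-\rho aK/2})$. Both weights are submultiplicative, so the lemma applies. Since $F_K$ does not depend on $r$ or on $X$, this proves (i).

For (iii), Proposition~\ref{PKdV} gives a global solution that remains in $\M_K$ and obeys \eqref{bounded}. By \cite[Theorem 1.5]{Wa}, the equation obtained from \eqref{KdV} by replacing $\partial_x$ with $\omega\cdot\nabla_\theta$ has a unique global solution in $H^s(\T^\nu)$ for data in that space, for each sufficiently large integer $s$. Let $G(\theta,t)$ be the solution with $G(\cdot,0)=F_K$; it is smooth. By uniqueness, $u(x,t)=G(\theta+\omega x,t)$. Thus $u(\cdot,t)$ is quasiperiodic with frequency vector $\omega$ for every $t$.
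\end{proof}

\end{document}
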